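# Dirac Eigenvalues of almost maximal Multiplicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(M,\Theta)$ be a closed spin manifold of dimension $m\geq 3$. For every Riemannian metric, the multiplicity of a Dirac eigenvalue $\lambda$ is $O(|\lambda|^{m-1})$, and the round sphere attains this bound. We prove that the exponent $m-1$ is attained on every $M$, by a single smooth metric. More precisely, along a sequence of eigenvalues taken from any given unbounded set of positive numbers, the multiplicities can be made to grow at any prescribed rate that is $o((\lambda/\log\lambda)^{m-1})$. Such metrics are dense in the $C^1$-topology. The same results hold for the Laplace operator on every closed manifold of dimension at least three. The proof uses rapidly oscillating conformal factors to imitate interactions between finitely many points, and arranges these interactions into a network with a large and stable kernel.

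## 1 Overview

### 1.1 Motivation

For a metric $g$ on $(M,\Theta)$, let $\mu^g(\lambda)$ be the multiplicity of $\lambda$ as an eigenvalue of the Dirac operator $D^g$, see Section 2.1. One would like to know what restrictions the topology of $M$ places on the function $\mu^g$.

Dahl [Dah05] prescribed finitely many simple eigenvalues and conjectured that multiplicities can be prescribed as well. Nowaczyk [Now15] showed that for $m\equiv 0,6,7 \bmod 8$ some metric has a multiple eigenvalue. He also raised the question of going beyond a finite part of the spectrum.

At infinity there is a universal restriction. The sharp remainder estimate in Weyl's law [Hör68, Ivr82] gives
$$\mu^g(\lambda)=O(|\lambda|^{m-1}). \tag{1.1}$$
The round sphere attains this order because of its isometry group, but many manifolds admit no metric with continuous symmetries.

**Problem 1.** Does every closed spin manifold of dimension $m\geq3$ carry a smooth metric with unbounded multiplicities? If so, how close can their growth come to (1.1)?

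### 1.2 Main Results and Structure

**Main Theorem 1** (almost maximal multiplicities). *Let $(M,\Theta)$ be a closed spin manifold of dimension $m\geq3$. Let $\mathcal S\subset(0,\infty)$ be unbounded and let $\nu:\mathcal S\to\mathbb N$ satisfy*
$$\nu(\lambda)\to\infty,\qquad \nu(\lambda)=o\big((\lambda/\log\lambda)^{m-1}\big)\qquad(\lambda\to\infty). \tag{1.2}$$
*Then there are a smooth metric $g$ and a sequence $\lambda_j\to\infty$ in $\mathcal S$ such that*
$$\mu^g(\lambda_j)/\nu(\lambda_j)\to1 .$$
*The metrics with this property are dense in the $C^1$-topology. For any metric $\tilde g$ and any non-empty open set $O\subset M$, one of them is a constant multiple of $\tilde g$ outside $O$.*

For example, $M$ has a metric with $\mu^g(\lambda)\geq\lambda^{m-1}(\log\lambda)^{-m}$ for infinitely many integers $\lambda$. So there is no manifold on which the exponent in (1.1) can be lowered.

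**Main Theorem 2** (the Laplace operator). *Main Theorem 1 holds on every closed manifold of dimension $m\geq3$, spin or not, if $\mu^g(\lambda)$ denotes the multiplicity of $\lambda^2$ as an eigenvalue of the Laplace operator on functions.*

The sequences we construct are very sparse, and we do not control the rest of the spectrum. We leave open whether the logarithm in (1.2) can be removed.

Section 2 collects facts about the sphere. Section 3 formulates an inductive step that adds one eigenvalue. Sections 4 and 5 supply its analytic and algebraic ingredients. The Main Theorems are proved in Sections 6 and 7.

#### Proof Strategy for Main Theorem 1

At a fixed eigenvalue, a conformal change of the metric amounts to a scalar potential. We start from a metric that contains a neighborhood of a great circle of the round sphere. It has many approximate eigenspinors with error $e^{-c\lambda}$. Making $p$ of them exact means solving about $p^2$ equations. First order perturbation theory at the round metric cannot do this for $p\gg\lambda^{m/2}$, since products of eigenspinors span only $O(\lambda^m)$ functions.

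We therefore first add a rapidly oscillating potential whose second order effect on the sphere is a mere shift of eigenvalues. Linearizing at this potential gives many new directions. At a cost of $e^{o(\lambda)}$, they let us couple the values of a spinor at any two nearby points with an arbitrary real weight. From such couplings we build a network whose kernel has dimension $p$ and can be restored after small errors. This stability allows us to repeat the construction infinitely often.

### 1.3 Comparison to earlier Results

Colin de Verdière [CdV87] prescribed any finite initial part of the Laplace spectrum in dimension $m\geq 3$. Lohkamp [Loh96] added geometric side conditions, and Jammes [Jam11] treated multiplicities for differential forms. Like [Dah05] and [Now15], these results concern finitely many eigenvalues. We know of no earlier construction of unbounded multiplicities on an arbitrary closed manifold, for either operator.

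In the opposite direction, the Laplace spectrum is generically simple [Uhl76]. Its multiplicities are $o(\lambda^{m-1})$ if the periodic geodesics have measure zero [DG75]. Zelditch [Zel96] proved that a metric whose whole spectrum is maximally degenerate is Zoll, which strongly restricts the topology. By Main Theorem 2, no topological restriction remains if one passes to a subsequence and allows a logarithmic loss.

Several ideas in the proof have precedents. Stability of multiplicities by transversality is due to Arnold [Arn72] and Colin de Verdière [CdV88], see also [GK24]. Linearizing at a perturbation with trivial net effect is in the spirit of Coron's return method [Cor07]. Producing interactions through auxiliary sites resembles the gadgets of [KKR06]. Localization by finite propagation speed comes from [CGT82].

### 1.4 Notation Conventions

Metrics are smooth and $\Delta\geq0$. Unmarked norms of spinor fields are $L^2$-norms. Most statements involve an integer $l$ and are asserted for all sufficiently large $l$. Exponents called $C$ depend only on $m$ and may change from line to line. Constants $c>0$ and constants in $O(\cdot)$ may depend on all fixed data, but not on $l$.

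## 2 A Short Review of Real Spinors and the Sphere

> **Abstract.** We fix conventions and describe the singular part of the Green kernel of the sphere.

### 2.1 Real Spinors

Let $\Sigma$ be an irreducible real $\mathrm{Cl}_m$-module, with a Euclidean product for which vectors act skew-symmetrically. Its commutant $\mathbb K$ is $\mathbb R$ for $m\equiv0,6,7$, is $\mathbb C$ for $m\equiv1,5$, and is $\mathbb H$ for $m\equiv2,3,4\bmod 8$. The image of $\mathrm{Cl}_m$ is $\operatorname{End}_{\mathbb K}\Sigma$, and the product is the real part of a Hermitian product $\langle\cdot,\cdot\rangle_{\mathbb K}$, see [LM89].

We use the Dirac operator of the associated real spinor bundle. The complex Dirac operator is its complexification if $\mathbb K=\mathbb R$, and is the same operator otherwise. Thus
$$\mu^g(\lambda):=\dim_{\mathbb K}\ker(D^g-\lambda)$$
is the spin multiplicity of [Now15]. All operators on spinors below are $\mathbb K$-linear. Conformal covariance [Hit74] gives
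$$\ker(D^{e^{2f}g}-\lambda)\cong\ker(D^g-\lambda+w(f)),\qquad w(f):=\lambda(1-e^f). \tag{2.1}$$

We identify symmetric operators with quadratic forms. If the block $A_{22}$ of a form on $Z_1\oplus Z_2$ is invertible, *eliminating* $Z_2$ means passing to the Schur complement $A_{11}-A_{12}A_{22}^{-1}A_{21}$. This preserves the dimension of the kernel.

### 2.2 The Round Sphere

Let $e_0,\dots,e_m$ be the standard basis of $\mathbb R^{m+1}$. Identify $\mathrm{Cl}_m$ with the even part of $\mathrm{Cl}_{m+1}$ by $e_i\mapsto e_0e_i$. The spinor bundle of the unit sphere is $S^m\times\Sigma$. A tangent vector $v$ at $x$ acts as $xv$, and $\nabla_v=\partial_v-\frac12xv$. One has [Bär96, DSS92]
$$D=\Gamma+\tfrac m2,\qquad \Gamma=\sum_{i<j}e_ie_j(x_i\partial_j-x_j\partial_i),\qquad \Delta=\Gamma(\Gamma+m-1),$$
where $\Delta$ acts on components. The word *degree* refers to the expansion in spherical harmonics. In degree $j\geq1$, the eigenvalues of $\Gamma$ are $j$ and $-(j+m-1)$. The space $\mathcal M_l:=\ker(\Gamma-l)$ consists of the homogeneous polynomials of degree $l$ that satisfy
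$$\partial_0\psi=\sum_{i\geq1}e_0e_i\,\partial_i\psi. \tag{2.2}$$

**Lemma 2.1** (functions of $D$). *The real functions of $D$ of finite rank are exactly the operators with kernel $\alpha(t)+\beta(t)\,x\wedge y$, where $t=\langle x,y\rangle$ and $\alpha,\beta$ are real polynomials.*

*Proof.* These functions are the operators $a(\Delta)+\Gamma b(\Delta)$ with finitely supported $a,b$. The kernels of the $a(\Delta)$ are exactly the polynomials in $t$, and $\Gamma_xt=x\wedge y$. ∎

Let $G^0$ be the inverse of $\Delta-l(l+m-1)$ in all degrees other than $l$, and zero in degree $l$. Put
$$G:=(\Gamma+l+m-1)G^0 .$$
Then $G=(\Gamma-l)^{-1}$ outside degree $l$, and $\|G\|\leq1$. Near $e_0$ we use the coordinates
$$x(\xi)=\frac{(1,\xi/l)}{\sqrt{1+|\xi|^2/l^2}},\qquad \xi\in\mathbb R^m .$$

**Lemma 2.2** (singular part of $G$). *There are a real number $\kappa$ with $|\kappa|\geq1$ and $\operatorname{End}_{\mathbb K}\Sigma$-valued kernels $H$, $R$ with the following properties.*

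1. *In the coordinates $(\xi,\eta)$, both kernels extend holomorphically to $|\xi|,|\eta|<4$. There $|R|\leq l^C$, and $H$ converges uniformly to a kernel $H_\infty$ as $l\to\infty$. At real points, $H(x,y)^*=H(y,x)$, and $H^*H=:|H|^2$ is a scalar.*
2. *With $s=l\operatorname{dist}(x,y)>0$,*
$$G(x,y)=\begin{cases}\kappa s^{-m}H+R,& m\text{ odd},\\ \kappa\log(s)H+s^{-m}R,& m\text{ even}.\end{cases}$$
3. *The real span of the products $H_\infty(0,\xi)H_\infty(\xi,\eta)H_\infty(\eta,0)$, for real $|\xi|,|\eta|<1$, contains $1$ and Clifford multiplication by every vector.*

*Proof.* **Step 1** (the radial equation). As a function of $s>0$, the kernel of $G^0$ solves
$$u''+\tfrac{m-1}{l}\cot(s/l)\,u'+\big(1+\tfrac{m-1}l\big)u=l^{-2}z_l(\cos(s/l)),$$
where $z_l$ is the kernel of the projection onto degree $l$. The right side is even, holomorphic and bounded by $l^C$ on $|s|<30$. On $|s|<20$, Frobenius' method gives an even holomorphic particular solution bounded by $l^C$, and two homogeneous solutions
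$$j_l(s),\qquad y_l(s)=s^{2-m}k_l(s)+c_l\,j_l(s)\log s .$$
Here $j_l,k_l$ are even, holomorphic and equal to $1$ at zero. As $l\to\infty$, the data $j_l,k_l,c_l$ converge to those of the Bessel equation
$$u''+\tfrac{m-1}su'+u=0.$$
For odd $m$ we have $c_l=0$. For even $m$ we have $c_\infty\neq0$, since Bessel functions of the second kind and integer order contain a logarithm.

The coefficient of $y_l$ in $G^0$ is $c\,l^{m-2}$, where $c$ is the constant of the Euclidean fundamental solution. The coefficient of $j_l$ is bounded by $l^C$. To see this, test the kernel against a bump supported in $\frac12<s<1$, where $j_l\geq\frac12$, and use that $G^0$ has norm at most one on every Sobolev space.

**Step 2** (definition of $H$). Put
$$H=s^ml^{-1}(\Gamma_x+l+m-1)y_l\quad(m\text{ odd}),\qquad H=l^{-1}(\Gamma_x+l+m-1)j_l\quad(m\text{ even}).$$
The functions $s^2$ and $l^{-1}\Gamma_x(s^2)$ are holomorphic in $(\xi,\eta)$. They converge to $|\xi-\eta|^2$ and to Clifford multiplication by $2(\xi-\eta)$. Moreover $H$ is a real combination of $1$ and $x\wedge y$ with coefficients depending only on $s$. This gives (1) and (2).

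**Step 3** (triangles). Let $u=y_\infty$ for odd $m$ and $u=j_\infty$ for even $m$. The angle $\theta=\arg(u+iu')$ extends analytically to $s=0$ and satisfies
$$\theta'=-1-(m-1)\frac{\sin2\theta}{2s}.$$
No affine function solves this equation. Hence $\delta(s):=2\theta(s)-\theta(2s)$ is not constant near zero, since otherwise $\theta'(s)=\theta'(2s)$ and $\theta'$ would be constant.

If $\xi-\eta=se$ with $|e|=1$, then $H_\infty(\xi,\eta)$ is a non-zero real multiple of $\cos\theta(s)+\sin\theta(s)\,e$. The product for the points $0,-se,-2se$ is therefore a non-zero multiple of $\cos\delta(s)+\sin\delta(s)\,e$. Choose a small $s$ for which both coefficients are non-zero, and use $e$ and $-e$. ∎

## 3 Round Tubes and Stable Constraints

> **Abstract.** We find suitable initial metrics, state the inductive step and fix the scales for its proof.

**Definition 3.1** (round tube). A *round tube* in $(M,g)$ is an open set that is spin isometric to a tubular neighborhood of a great circle in a round $m$-sphere of some radius.

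Since $m\geq3$, every round tube contains two round tubes with disjoint compact closures.

**Lemma 3.2** (existence of tubes). *Any metric $\tilde g$ can be changed inside a given non-empty open set so that this set contains a round tube. Moreover, the metrics that contain a round tube are $C^1$-dense.*

*Proof.* For the first claim, insert the complement of a small cap in $S^m$, which is a disc. We turn to the second claim.

**Step 1** (a quotient of a tube). By the Lyusternik–Fet theorem, $\tilde g$ has a closed geodesic. Since $m\geq3$, we can perturb it to an embedded closed curve $\gamma$, of some length $\ell$, whose curvature vector $k_\gamma$ is arbitrarily small. In Fermi coordinates,
$$\tilde g=(1-2\langle k_\gamma,y\rangle)dt^2+|dy|^2+O(|y|^2),$$
and the ends $t=0,\ell$ are glued by the normal holonomy. Let $A$ be a small element of the Lie algebra of a maximal torus containing this holonomy.

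Write the metric of a sphere of radius $r$ around a geodesic in a normal frame that rotates with velocity $A$. The result is $dt^2+|dy+Ay\,dt|^2+O(|y|^2)$, and it is compatible with the gluing. Its difference from $\tilde g$ vanishes on $\gamma$ and has derivative $O(|k_\gamma|+|A|)$ there. So for any $r$, inserting it with a sufficiently thin cutoff is a $C^1$-small change.

The new spin holonomy $h$ of $\gamma$ does not depend on $r$. As $A$ varies, it fills an open subset of a maximal torus of $\mathrm{Spin}(m-1)$. Choose $A$ and an odd integer $q$ with $h^q=-1$, and put $r=q\ell/2\pi$. The $q$-fold cover of a neighborhood of $\gamma$ is then a tube around a great circle. It has the spin structure of the sphere, because there the spin holonomy of a great circle is also $-1$.

**Step 2** (an embedded tube). A non-trivial deck transformation has the form $(R_1,R_2)\in\mathrm{SO}(2)\times\mathrm{SO}(m-1)$ with $R_1\neq\pm1$. Nearby great circles are given by graphs of small linear maps $B:\mathbb R^2\to\mathbb R^{m-1}$. Such a circle is disjoint from its image if $BR_1-R_2B$ is injective.

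Choose a plane on which $R_2$ is a rotation, and identify it and $\mathbb R^2$ with $\mathbb C$. Then $Bz=z$ or $Bz=\bar z$ gives an injective map. Hence a generic $B$ works for all deck transformations, and a thin tube around the corresponding circle embeds in $M$. ∎

Fix an open set $O\subset M$. The multiplicities already achieved will be recorded in the following form.

**Definition 3.3** (stable triple). A *stable triple* $(g,U,\Phi)$ consists of a metric $g$, a round tube $U\subset O$, and a smooth map $\Phi$ from a neighborhood of $0\in C^2(M)$ to some $\mathbb R^J$, $J\geq0$. We require that $\Phi(0)=0$ and that $d\Phi(0)$ maps $\{h\in C_c^\infty(O): h|_U=0\}$ onto $\mathbb R^J$.

**Theorem 3.4** (adding an eigenvalue). *Let $(g,U,\Phi)$ be stable, let $k\geq2$ and $\varepsilon>0$, and assume (1.2). There is a constant $C_0$ such that for every sufficiently large $\lambda\in\mathcal S$ the following exist:*

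1. *a smooth function $f$, constant outside $O$, with $\|f\|_{C^k}<\varepsilon$;*
2. *a stable triple $\big(e^{2f}g,\,U'',\,(\Phi(f+\cdot),\Psi)\big)$ such that every smooth zero $f'$ of $\Psi$ satisfies*
$$\big|\mu^{e^{2(f+f')}g}(\lambda)-\nu(\lambda)\big|\leq C_0 .$$

The proof ends in Section 6.1. Until then we use the following setting.

**Normalization.** Put $p=\nu(\lambda)$. Choose $h_1,\dots,h_J\in C_c^\infty(O)$ vanishing on $U$ such that $d\Phi(0)h_1,\dots,d\Phi(0)h_J$ is a basis. Let $r$ be the radius of the sphere belonging to $U$. Choose $t_0=O(1/\lambda)$ such that $\lambda re^{t_0}=l+\frac m2$ with $l\in\mathbb N$. The implicit function theorem gives $t_i=O(1/\lambda)$ such that $f_\lambda=t_0+\sum t_ih_i$ is a zero of $\Phi$.

Replace $g$ by $(re^{t_0})^{-2}e^{2f_\lambda}g$ and $\Phi$ by $\Phi(f_\lambda+\cdot)$. We may then assume
$$U\subset S^m,\qquad\lambda=l+\tfrac m2 .$$
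The data now depend on $l$. However, $g$ converges in $C^\infty$, the map $\Phi$ has uniform $C^2$-bounds on a fixed ball, and $\det(d\Phi(0)h_i)$ stays away from zero. Only these bounds will be used.

Fix round tubes $U',U''$ with disjoint compact closures in $U$. We may assume that $U'$ surrounds the circle $x_2=\dots=x_m=0$. Fix $\chi\in C_c^\infty(U')$ equal to $1$ near this circle. We choose $\chi$ in the Gevrey class, which here means that its derivatives of order $j\geq1$ are bounded by $(j^2/c)^j$.

**Scales.** Let $v=v(m)$ be the number of vertices of the graph defined in Section 5.2. Put
$$n=\lceil(vp)^{1/(m-1)}\rceil,\qquad T=l^n .$$
By (1.2), $n\to\infty$ and $T=e^{o(l)}$. Thus $T$ eventually exceeds every fixed power of $l$. A quantity is *negligible* if it is $O(T^{-B})$ for every $B$. In particular, $e^{-cl}$ is negligible.

## 4 Point Interactions

> **Abstract.** We show that the forms $\langle\varphi(x),H(x,y)\varphi(y)\rangle$ arise, to high precision, from the second order effect of scalar potentials.

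### 4.1 Reduction to the Sphere

Let $P=D^g-\lambda$. Let $Z$ be its spectral subspace for $[-1,1]$, with orthogonal projection $\Pi$. Let $G_M$ be $P^{-1}$ on $Z^\perp$ and zero on $Z$. By elliptic estimates, $\dim Z\leq l^C$ and $\|\varphi\|_{C^j}\leq l^{j+C}\|\varphi\|$ on $Z$ for each fixed $j$.

For a potential $w$ with $\|w\|_\infty\leq\frac12$, eliminating $Z^\perp$ from $P+w$ gives a symmetric operator on $Z$,
$$S(w)=\Pi\big(P+w-wG_Mw\big)\Pi+O(\|w\|_\infty^3). \tag{4.1}$$
It is analytic in $w$, and the derivative of the remainder is $O(\|w\|_\infty^2)$.

Let $L$ be the space of spinor fields on $S^m$ of degree at most $l^3$. For $\varphi\in Z$, regard $\chi\varphi$ as a field on $S^m$ and let $\hat\varphi$ be its projection to $L$.

**Lemma 4.1** (regularity). *Let $\varphi\in Z$, $\|\varphi\|=1$. Then $\varphi(x(\xi))$ extends holomorphically to $|\xi|<4$, where it is bounded by $l^C$. Moreover $\|\chi\varphi-\hat\varphi\|\leq e^{-l}$.*

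*Proof.* Write $\varphi$ as a sum of orthogonal eigenspinors $\varphi_i$. On $U$ they satisfy $\Gamma\varphi_i=\alpha_i\varphi_i$ with $|\alpha_i-l|\leq1$. Hence $\sum_i|x|^{\alpha_i}\varphi_i(x/|x|)$ is harmonic on the cone over $U$. On the part where $||x|-1|<\delta$, its $L^2$-norm is $O(e^{2l\delta})$.

We apply Cauchy's estimates for harmonic functions. Taking for $\delta$ a large fixed multiple of $1/l$ gives the first claim. Taking $\delta=cj/l$ bounds the derivatives of order $1\leq j\leq l$ on $\operatorname{supp}\chi$ by $l^C(l/c)^j$. It follows that $\|\Delta^j(\chi\varphi)\|\leq l^C(l^2/c)^{2j}$ for $2j\leq l$. Since $\Delta\geq l^6$ on $L^\perp$, the choice $j=\lfloor l/2\rfloor$ gives the second claim. ∎

Let $Y$ be the space of real quadratic forms on $L$. Put $d=\dim Y$ and $\Lambda=d^{130}$, so that $l^5\leq\Lambda\leq l^C$. We measure scalar functions on $S^m$ in the rotation invariant Sobolev norm of order $k+m+1$, written $\|\cdot\|_s$. Let $\mathcal V$ be the space of functions of finite norm that have no component of degree $\leq\Lambda$. Define
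$$q(V,V')(\psi)=\langle V\psi,GV'\psi\rangle_{L^2(S^m)} .$$
This gives a symmetric bilinear, $\mathrm{Spin}(m+1)$-equivariant map $q:\mathcal V\times\mathcal V\to Y$.

**Lemma 4.2** (locality). *Let $V,V'\in\mathcal V$ be smooth and bounded by $1$, and let $\varphi\in Z$, $\|\varphi\|=1$. Then*
$$\|\Pi(\chi V\varphi)\|\qquad\text{and}\qquad\langle\chi V\varphi,G_M\chi V'\varphi\rangle-q(V,V')(\hat\varphi)$$
*are uniformly negligible.*

*Proof.* By polarization we may take $V=V'$. Put $F=\chi V\varphi$. On the sphere, $F$ differs negligibly from $V\hat\varphi$, which has no component of degree $\leq l^4$.

Let $\zeta$ be the square of the Fourier transform of an even, non-negative Gevrey bump with integral one and small support. Then $\zeta(0)=1$, $\zeta\geq\frac14$ on $[-1,1]$, and $0\leq\zeta(t)=O(e^{-c\sqrt{|t|}})$. Put $h(t)=(1-\zeta(t))/t$. By the Paley–Wiener theorem, the Fourier transforms of $\zeta$ and $h$ are supported in a small fixed interval. By finite propagation speed, $\langle F,\zeta(P)F\rangle$ and $\langle F,h(P)F\rangle$ therefore have the same values on $M$ as on $S^m$.

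On $S^m$, the first number is negligible, and the second differs negligibly from $q(V,V)(\hat\varphi)$. The claims follow from
$$1_{|t|\leq1}+\big|t^{-1}1_{|t|>1}-h(t)\big|=O(\zeta(t)).\qquad∎$$

### 4.2 A Background Potential

**Lemma 4.3** (background). *There is a polynomial $V_0\in\mathcal V$ with $\|V_0\|_s\leq l^C$ and the following properties.*

1. *$q(V_0,V_0)$ is the form of a real function of $D$. In particular, its operator acts on $\mathcal M_l$ as a number $\beta$ with $|\beta|\leq l^C$.*
2. *For all $V,V'\in\mathcal V$ there is a polynomial $W\in\mathcal V$ with $q(V_0,W)=q(V,V')$ and $\|W\|_s\leq l^C\|V\|_s\|V'\|_s$.*

*Proof.* **Step 1** (a good basis). Let $Y'\subset Y$ be the span of the values of $q$. Choose polynomials $W_a\in\mathcal V$ of norm at most one such that the $y_a=q(W_a,W_a)$ form a basis of $Y'$ whose determinant is at least half the supremum over all such choices. By Cramer's rule and polarization, each coordinate of $q$ in this basis is a bilinear form of norm at most $2$.

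Put $y_0=\sum_a\int\gamma y_a\,d\gamma$, with the Haar probability measure of $\mathrm{Spin}(m+1)$. Since the $W_a$ are polynomials, $G$ can be truncated to finite rank in this expression. The kernel of $y_0$ is then the truncated kernel multiplied by
$$\sum_a\int(\gamma W_a)(x)(\gamma W_a)(y)\,d\gamma,$$
which is a polynomial in $\langle x,y\rangle$. By Lemma 2.1, $y_0$ is the form of a function of $D$.

**Step 2** (two averages). Let $\vartheta=\sum_\pi(\dim\pi)\operatorname{tr}\pi$, summed over the distinct irreducible representations in $Y\otimes\mathbb C$. Then $\vartheta$ is real, $|\vartheta|\leq d^2$, and
$$\int\vartheta(\gamma)\,\gamma y\,d\gamma=y\qquad(y\in Y).$$
The harmonics of degree $j$ form an absolutely irreducible representation of dimension at least $j$. Schur's orthogonality relations and the Cauchy–Schwarz inequality give
$$\int|\langle\gamma W,W'\rangle_s|\,d\gamma\leq\Lambda^{-1/2}\|W\|_s\|W'\|_s\qquad(W,W'\in\mathcal V). \tag{4.2}$$

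**Step 3** (random rotations). Let $I=d^{40}$. Take independent Haar distributed elements $\gamma_{ai}$, $1\leq i\leq I$. For $t=(t_a)$ put
$$V(t)=I^{-1/2}\sum_{a,i}\big(1+t_a\vartheta(\gamma_{ai})\big)\,\gamma_{ai}W_a .$$
Write
$$q(V(t),V(t))=y_0+2\sum_at_ay_a+\sum_at_a^2\int\vartheta^2\,\gamma y_a\,d\gamma+e(t). \tag{4.3}$$
The first three terms are the expectation of the diagonal part of the double sum. The error $e$ is a quadratic polynomial with $O(d^3)$ scalar coefficients. Each has expected modulus
$$O\big(d^5I^{-1/2}+d^6I\Lambda^{-1/2}\big).$$
Here the first term is the variance bound for the diagonal part, and the second comes from applying (4.2) to the other pairs. Hence for some choice of the $\gamma_{ai}$, the moduli of all coefficients of $e$ add up to at most $d^{-11}$.

**Step 4** (conclusion). On the cube $\max|t_a|\leq d^{-10}$, the last two terms of (4.3) have size $O(d^{-11})$ and derivative $O(d^{-5})$ in the maximum norm. The contraction principle gives a solution of $q(V(t),V(t))=y_0$. At this solution, the derivative of (4.3) has an inverse of norm at most one. Put $V_0=V(t)$. The affine map $V$ has coefficients bounded by $d^C$, and the coordinates of $q(V,V')$ are at most $2\|V\|_s\|V'\|_s$. This proves (2). ∎

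### 4.3 Extracting the Singularity

Put $\omega(s)=\operatorname{sgn}s$ for odd $m$, and $\omega(s)=s^m\log|s|$ for even $m$.

**Lemma 4.4** (moments). *Let $Q$ be an integer with $2m\leq Q\leq l$, and let $0<r,s_0\leq1$. There is a signed measure $z$ on $r\leq|s|\leq2r$, of total variation $\|z\|\leq r^{-Q-m}l^{CQ}$, such that*
$$\int s^i\,dz=0\quad(0\leq i<2Q+m),\qquad\int s^i\omega(s)\,dz=\begin{cases}s_0^i,&0\leq i<Q,\\0,&Q\leq i<2Q.\end{cases}$$

*Proof.* Let $p_1,p_2$ be polynomials of degrees less than $2Q+m$ and $2Q$. We claim that the coefficients of $p_2$ are bounded by
$$l^{CQ}\sup_{1\leq|t|\leq2}|p_1+\omega p_2|.$$
For odd $m$, apply Lagrange interpolation to $p_1\pm p_2$ on the two intervals.

For even $m$, substitute $t=e^u$. The function becomes $\sum_{i<2Q+m}(\alpha_i+\beta_iu)e^{iu}$, where the $\beta_i$ are the coefficients of $t^mp_2$. The operator $(\partial_u-i)\prod_{j\neq i}(\partial_u-j)^2$ maps it to $\beta_ie^{iu}\prod_{j\neq i}(i-j)^2$. Integrating by parts against a fixed non-negative Gevrey bump in $(0,\log2)$ proves the claim.

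By the Hahn–Banach theorem, any linear combination of the coefficients of $p_2$ is represented by a measure on $1\leq|t|\leq2$ with the corresponding bound. Now rescale by $s=rt$. The terms containing $\log r$ drop out because the polynomial moments vanish. ∎

**Theorem 4.5** (point interactions). *For every $B\in\mathbb N$ there is $B'$ with the following property. Let $x\neq y$ have coordinates of modulus at most $1/(2l)$. Then there are smooth functions $V_x$ and $W_{xy}\in\mathcal V$, with $\|V_x\|_s,\|W_{xy}\|_s\leq T^{B'}$, such that for all $\varphi\in Z$ with $\|\varphi\|=1$,*
$$\big|\langle\chi V_x\varphi,\varphi\rangle-|\varphi(x)|^2\big|\leq T^{-B},\qquad\big|q(V_0,W_{xy})(\hat\varphi)-\langle\varphi(x),H(x,y)\varphi(y)\rangle\big|\leq T^{-B}.$$

*Proof.* **Step 1** (along a geodesic). Let $\gamma$ be the geodesic of speed $1/l$ with $\gamma(0)=x$ and $\gamma(s_0)=y$, where $0<s_0\leq1/l$. By Lemmas 2.2 and 4.1, for real $0<|s|\leq1$,
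$$\kappa^{-1}s^m\big\langle\varphi(x),G(x,\gamma(s))\varphi(\gamma(s))\big\rangle=\omega(s)F_1(s)+F_2(s).$$
Here $F_1(s)=\langle\varphi(x),H(x,\gamma(s))\varphi(\gamma(s))\rangle$, and both $F_i$ are holomorphic and bounded by $l^C$ on the unit disc.

Take $z$ from Lemma 4.4 with $Q=(B+1)n$. For $r$ take a negative power of $l$, with exponent depending only on $m$, so small that
$$\|z\|(6\Lambda r)^{2Q}\leq r^{Q-m}l^{CQ}(6\Lambda)^{2Q}\leq l^{-Q}.$$
Let $z'$ be the image of $\kappa^{-1}s^mz$ under $\gamma$. Expanding $F_1,F_2$ to order $2Q$ gives
$$\int\langle\varphi(x),G(x,y')\varphi(y')\rangle\,dz'(y')=F_1(s_0)+O(l^{C-Q}). \tag{4.4}$$
In the same way, Bernstein's inequality gives
$$\Big|\int u\,dz'\Big|\leq l^{-Q}\|u\|_\infty\qquad\text{for all $u$ of degree}\leq3\Lambda. \tag{4.5}$$

**Step 2** (smoothing). Mollify $\delta_x$ and $z'$ at a scale that is a sufficiently small fixed power of $T$. Call the results $V_x$ and $V_z$. Their Sobolev norms are bounded by a fixed power of $T$. The integrands in (4.4) and (4.5) have Lipschitz constants at most $l^C$ near the supports, for $\|u\|_\infty\leq1$. So both estimates persist up to a constant factor, and $V_x$ has the required property. By Lemma 4.1,
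$$q(V_x,V_z)(\hat\varphi)=F_1(s_0)+O(l^{C-Q}).$$

**Step 3** (removing low degrees). By (4.5), the part of $V_z$ of degree $\leq3\Lambda$ is bounded by $l^{C-Q}$. Removing it changes $q(V_x,V_z)(\hat\varphi)$ by $O(l^{C-Q})$. Indeed $\|V_x\|_{L^1}=1$, the operator $G$ preserves degrees, and $L^\infty$-norms in degree $\leq4\Lambda$ are at most $l^C$ times $L^2$-norms.

After this, removing the part of $V_x$ of degree $\leq\Lambda$ changes nothing, because $\Lambda+l^3<3\Lambda-l^3$. Both functions now lie in $\mathcal V$, and Lemma 4.3(2) provides $W_{xy}$. Finally $l^{C-Q}=l^CT^{-B-1}=o(T^{-B})$. ∎

## 5 Networks with large Kernel

> **Abstract.** We choose the points and the weights of their interactions.

### 5.1 Interpolation

Let $X_0$ be the grid with coordinates $\xi\in\{0\}\times l^{-3}\{1,\dots,n\}^{m-1}$.

**Lemma 5.1** (interpolation). *There is $C_1=C_1(m)\geq1$ with the following property. Let $X$ arise from a subset of $X_0$ by changing each coordinate by at most $T^{-C_1}$. Then there is a linear map $\Sigma^X\to\mathcal M_l$, $u\mapsto\psi_u$, with $\psi_u|_X=u$ and*
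$$|\psi_u(x)|\leq T^C(x_0^2+x_1^2)^{l/4}|u|\qquad(x\in S^m). \tag{5.1}$$

*Proof.* First let $X=X_0$, which lies in $\{x_1=0\}$. Lagrange interpolation in the variables $x_i/x_0$, $i\geq2$, gives a homogeneous polynomial $\psi^0(x_0,x_2,\dots,x_m)$ of degree $l$ with the values $u$. It has degree at most $mn\leq l/2$ in $(x_2,\dots,x_m)$. The sum of the norms of its coefficients is at most $T^C|u|$.

Put $J_i=e_0e_i$. Equation (2.2) reads $\partial_1\psi=(\mathcal A+\mathcal B)\psi$, where
$$\mathcal A=-J_1\partial_0,\qquad\mathcal B=J_1\sum_{i\geq2}J_i\partial_i .$$
These operators anticommute, and $\mathcal B^{mn+1}\psi^0=0$. By Duhamel's formula, the solution with initial value $\psi^0$ is
$$\psi_u=\sum_{j\leq mn}\int e^{\tau\mathcal A}\mathcal B^j\psi^0\,dt_1\cdots dt_j .$$
The integral runs over ordered $t_i$ between $0$ and $x_1$. The number $\tau$ is the alternating sum of the increments, so $|\tau|\leq|x_1|$.

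Each application of $\mathcal B$ multiplies the coefficient sum by at most $mn$. Also $e^{\tau\mathcal A}x_0^i=(x_0-\tau J_1)^i$ has norm $(x_0^2+\tau^2)^{i/2}$, and only exponents $i\geq l/2$ occur. This proves (5.1).

Bernstein's inequality now bounds $d\psi_u$ by $T^C|u|$. For large $C_1$, evaluation at the moved points is therefore within $\frac12$ of the identity, and we compose with its inverse. ∎

By (5.1) and Cauchy's estimates, $\psi_u$ and any fixed number of its derivatives are negligible where $\chi\neq1$, for $|u|\leq1$.

### 5.2 The Network

For a real symmetric array $a=(a_{xy})_{x,y\in X}$ define a symmetric operator on $\Sigma^X$ by
$$\langle A(a)u,u\rangle=\sum_xa_{xx}|u_x|^2+\sum_{x\neq y}a_{xy}\langle u_x,H(x,y)u_y\rangle .$$
There is only one real weight for each pair of points. We obtain matrix-valued weights by using auxiliary points.

Let $v_1,\dots,v_N$ be a real orthonormal basis of $\Sigma$. Consider the graph with a center $o$ and terminals $1,\dots,N$, in which each terminal is joined to $o$ by $N^2$ paths of $3(2m+1)$ edges. All interior vertices of these paths are distinct. Its number of vertices is the number $v$ used in Section 3.

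**Theorem 5.2** (network). *There are a set $X$ as in Lemma 5.1 and an array $a_0$ with $|a_0|\leq T^C$ such that the following hold.*

1. *The kernel $\mathcal K$ of $A(a_0)$ has $\mathbb K$-dimension $p$. All other eigenvalues have modulus at least $T^{-C}$.*
2. *Every symmetric $\mathbb K$-linear operator $b$ on $\mathcal K$ is the restriction of the form $A(a(b))$, where $a(b)$ is linear in $b$ and $|a(b)|\leq T^C\|b\|$.*

*Proof.* **Step 1** (non-degeneracy). A *placement* $\xi$ assigns a point to each vertex of the graph. For a path $\pi$ from a terminal to $o$, let $H_\pi$ be the ordered product of the kernels $H$ along its edges. For two placements $\xi,\xi'$ consider the real linear maps
$$M_i:\mathbb R^{N^2}\to\operatorname{End}_{\mathbb K}\Sigma,\qquad t\mapsto\sum_{\pi\text{ from }i}t_\pi H_\pi(\xi),$$
$$M':\mathbb R^N\to\mathbb K,\qquad t\mapsto\sum_it_i\langle v_i,H(\xi_i,\xi'_1)v_1\rangle_{\mathbb K}.$$
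Put
$$\Xi(\xi,\xi')=\det(M'M'^*)\prod_i\det(M_iM_i^*)\prod_{\text{edges of }\xi}|H|^2 .$$
This is a polynomial in the entries of $H$. By Lemma 2.2 it converges, with all derivatives, to an analytic function $\Xi_\infty$.

No factor of $\Xi_\infty$ vanishes identically. This is clear for the edge factors. For $M'$, place all terminals of $\xi$ at one point with $H_\infty(\xi_i,\xi_1')\neq0$. For $M_i$, place both $i$ and $o$ at the origin, and let each path run through $2m+1$ triangles. By Lemma 2.2(3), the resulting products span the image of $\mathrm{Cl}_m$, which is $\operatorname{End}_{\mathbb K}\Sigma$. Hence $\Xi_\infty\not\equiv0$.

**Step 2** (choice of $X$). Some directional derivative of $\Xi_\infty$, of some order $j$, is non-zero at the origin. The same derivative of $\Xi$ is then bounded below on a fixed neighborhood. For $j\geq1$, a function on an interval with $|u^{(j)}|\geq c$ satisfies $|\{|u|<t\}|=O(t^{1/j})$, see [CCW99]. The case $j=0$ is trivial. So in this neighborhood the set $\{|\Xi|<t\}$ has volume $O(t^{1/C})$.

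Distribute $vp$ points of $X_0$ among $p$ copies of the graph. Move every coordinate independently and uniformly by at most $T^{-C_1}$. The probability that $|\Xi|<T^{-C_2}$ for some ordered pair of different copies is
$$O\big(p^2\,T^{2mvC_1-C_2/C}\big).$$
This is less than one for large $C_2=C_2(m)$, and we fix an outcome for which the event does not occur. All factors of $\Xi$ are bounded above. Hence $|H|\geq T^{-C}$ on all edges, and all maps $M_i$, $M'$ have right inverses bounded by $T^C$.

**Step 3** (one copy). On a path $\pi$ from $i$ to $o$, give the first edge the weight $t_\pi$. Give the second, fourth, sixth, … edge the weight $-|H|^{-2}$, and the remaining edges the weight $1$. Interior vertices get diagonal weight zero.

Eliminating $u_1,u_2$ from a form
$$2\langle u_0,B_1u_1\rangle+2\langle u_1,B_2u_2\rangle+2\langle u_2,B_3u_3\rangle$$
leaves $-2\langle u_0,B_1(B_2^*)^{-1}B_3u_3\rangle$. For $B_2=-H/|H|^2$ we have $-(B_2^*)^{-1}=H$. Since $\pi$ has an odd number of edges, eliminating its interior leaves $2t_\pi\langle u_i,H_\pi u_o\rangle$.

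Put $L_i=N^{-1/2}v_i\langle v_1,\cdot\rangle_{\mathbb K}$, and choose the $t_\pi$ such that $M_it=-L_i$. Give the center and the terminals diagonal weight one. After elimination we obtain
$$|u_o|^2+\sum_i|u_i|^2-2\sum_i\langle u_i,L_iu_o\rangle=\sum_i|u_i-L_iu_o|^2+|u_o|^2-|\langle v_1,u_o\rangle_{\mathbb K}|^2 .$$
This form does not depend on $l$. Its kernel is the $\mathbb K$-line spanned by the vector with $u_o=\sqrt N\,v_1$ and $u_i=v_i$.

The number of eliminations per copy is bounded, and all matrices and inverses involved are bounded by $T^C$. So the original form has a kernel of dimension one and a gap of size $T^{-C}$. Its kernel vector with terminal values $v_i$ has norm between $1$ and $T^C$. Doing this in every copy defines $a_0$ and proves (1).

**Step 4** (coupling the copies). Use these kernel vectors as a basis of $\mathcal K$, and represent forms by Hermitian matrices over $\mathbb K$. A diagonal weight at terminal $1$ of a copy produces the corresponding real diagonal entry. Weights $t_i$ between the terminals of one copy and terminal $1$ of another produce the entry $M't$, its conjugate, and no other entries. The right inverses from Step 2 give (2). ∎

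## 6 Higher Multiplicities

> **Abstract.** We realize the network by a conformal factor while keeping the old constraint, and then pass to the limit.

### 6.1 Proof of Theorem 3.4

The unknown is a symmetric operator $b$ on $\mathcal K$ with $\|b\|\leq1$. In Steps 1 to 4, every estimate for a quantity depending on $b$ also holds for its first derivative in $b$.

**Step 1** (the potential). Put $\eta_0=T^{-B}$, where $B=B(m)$ is large. Apply Theorem 4.5 with exponent $3B$. With $a=a_0+a(b)$, put
$$W(b)=-\tfrac12\sum_{x\neq y}a_{xy}W_{xy},\qquad V(b)=\sum_xa_{xx}V_x .$$
Let $\sigma$ be a fixed negative power of $T$. Choose it so small that $\sigma^{1/5}\leq\eta_0^2$, and that $|\beta|$ and the norms of $V_0$, $W(b)$, $V(b)$ are at most $\sigma^{-1/50}$. For a number $\eta\in[0,\eta_0]$ to be chosen in Step 4, define
$$w_0(b)=\sigma^2\beta-\sigma^{9/4}\eta+\chi\big(\sigma V_0+\sigma^{5/4}W(b)+\sigma^{9/4}V(b)\big). \tag{6.1}$$
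The function $f_0(b)=\log(1-w_0(b)/\lambda)$ satisfies $w(f_0)=w_0$ and $\|f_0\|_{C^k}\leq\sigma^{0.95}$. Outside $U'$ it is a constant independent of $b$.

**Step 2** (keeping the old constraint). Let $\rho=\sigma^\theta$ with $\theta>0$. Take a partition of unity $(\tau_\alpha)$ with $O(\rho^{-m})$ members, each supported in a ball of radius $\rho$ and of $C^k$-norm $O(\rho^{-k})$. Expanding $\det(d\Phi(0)h_i)$ multilinearly, we find $\tilde h_i=\tau_{\alpha_i}h_i$ with
$$|\det(d\Phi(0)\tilde h_i)|\geq c\rho^{mJ}.$$
By Cramer's rule, the inverse of this matrix is bounded by a power of $1/\rho$ with exponent depending only on $m$ and $J$.

Choose $\theta=\theta(m,J,k)$ small. The contraction principle then gives smooth functions $t_i(b)$ such that
$$f(b):=f_0(b)+\sum_it_i(b)\tilde h_i\quad\text{satisfies}\quad\Phi(f(b))=0,\qquad\|f(b)\|_{C^k}\leq\sigma^{0.9}.$$
Put $w=w(f(b))$. Then $\|w\|_\infty\leq\sigma^{0.85}$. The difference $w-w_0$ is supported in $\Omega=\bigcup\operatorname{supp}\tilde h_i$. This set is disjoint from $U$ and is covered by $J$ balls of radius $\rho$.

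**Step 3** (a subspace of bounded codimension). Let $Z'\subset Z$ be spanned by the eigenvectors of the form $\int_\Omega|\varphi|^2$ with eigenvalue at most $\sigma^6$. If $\varphi\in Z$ vanishes to order $\lceil4/\theta\rceil$ at the centers of the $J$ balls, Taylor's theorem gives $\int_\Omega|\varphi|^2\leq\sigma^6\|\varphi\|^2$. By the min-max principle,
$$\operatorname{codim}Z'\leq C_0,$$
with $C_0$ independent of $l$. For $\varphi\in Z'$ we have $\|(w-w_0)\varphi\|\leq\sigma^3\|\varphi\|$.

Let $|u|\leq1$. The field $P(\chi\psi_u)=d\chi\cdot\psi_u$ is negligible in every fixed Sobolev norm. So is $(1-\Pi)\chi\psi_u=G_MP(\chi\psi_u)$. Since $\chi\psi_u$ vanishes on $\Omega$, the component of $\Pi\chi\psi_u$ orthogonal to $Z'$ is $\sigma^{-3}$ times a negligible quantity. Thus the projection of $\chi\psi_u$ to $Z'$ differs negligibly from $\chi\psi_u$, also in $C^0$.

After a negligible correction we obtain a right inverse $\iota$ of the evaluation map $\operatorname{ev}:Z'\to\Sigma^X$. It satisfies $\|\iota\|\leq T^C$, and $\iota u-\chi\psi_u$ and $P\iota u$ are negligible.

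**Step 4** (the effective operator). Let $S'(w)$ be the restriction of the form $S(w)$ to $Z'$. Define a form on $Z'$, independent of $b$ and $\eta$, by
$$\langle E\varphi,\varphi\rangle=\sigma^{-9/4}\Big(\langle P\varphi,\varphi\rangle+\sigma^2\beta\|\varphi\|^2-\sigma^2q(V_0,V_0)(\hat\varphi)\Big).$$
In the linear and quadratic terms of (4.1), we may replace $w$ by $w_0$ at a cost of $O(\sigma^3)$. By Lemma 4.2, the terms linear in $V_0$ and $W$ are negligible. The quadratic term is
$$-\sigma^2q(V_0,V_0)(\hat\varphi)-2\sigma^{9/4}q(V_0,W)(\hat\varphi)+O(\sigma^{2.46})\|\varphi\|^2 .$$
The remainder in (4.1) is $O(\sigma^{2.55})$. Theorem 4.5 now gives
$$\sigma^{-9/4}S'(w)=E-\eta+\operatorname{ev}^*A\big(a_0+a(b)\big)\operatorname{ev}+O(\eta_0^2), \tag{6.2}$$
since the total error is $O(T^{C-3B}+\sigma^{1/5})$.

The operator $E$ may be large, but $E\iota$ is negligible. Indeed, $\widehat{\iota u}$ differs negligibly from $\psi_u\in\mathcal M_l$. By Lemma 4.3(1), the bilinear form of $q(V_0,V_0)$ has the value $\beta\langle\psi_u,\hat\varphi\rangle=\beta\langle\chi\psi_u,\varphi\rangle$ on $(\psi_u,\hat\varphi)$. This cancels the term containing $\beta$.

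The restriction of $E$ to $\ker\operatorname{ev}$ has at most $l^C$ eigenvalues. Choose $\eta\in[0,\eta_0]$ at distance at least $\eta_0/T$ from all of them.

**Step 5** (solving for $b$). Write the elements of $Z'$ as $\iota u+\varphi$ with $u\in\Sigma^X$ and $\varphi\in\ker\operatorname{ev}$. In (6.2), the block on $\ker\operatorname{ev}$ has an inverse of norm $O(T/\eta_0)$. The mixed block is $O(T^C\eta_0)$. The $b$-derivatives of both blocks are $O(T^C\eta_0^2)$. Eliminating $\ker\operatorname{ev}$ therefore gives
$$A(a_0)+A(a(b))+O(T^C\eta_0),$$
with the same bound for the derivative of the error.

For $\|b\|\leq\sqrt{\eta_0}$ and large $B$, Theorem 5.2 allows us to eliminate $\mathcal K^\perp$ as well. The result is a symmetric operator $F(b)$ on $\mathcal K$ with
$$F(b)=b+O(T^C\eta_0),\qquad dF(b)=\mathrm{id}+O(T^C\sqrt{\eta_0}).$$
The exponents $C$ here do not depend on $B$. So for large $B$, the map $b\mapsto b-F(b)$ is a contraction of the ball $\|b\|\leq\sqrt{\eta_0}$. At its fixed point $b_*$ we have $F(b_*)=0$, and $dF(b_*)$ is invertible.

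**Step 6** (the new constraint). Put $f=f(b_*)$. This function is constant on $U''$, so $U''$ is a round tube for $e^{2f}g$. It is also constant outside $O$. Its $C^k$-norm tends to zero, as does that of the normalizing function $f_\lambda$.

For small $f'\in C^2(M)$, let $\Psi(f')$ be the result of applying the same two eliminations to $\sigma^{-9/4}S'(w(f+f'))$. This map is smooth near zero and $\Psi(0)=0$.

If $\Psi(f')=0$, then $\ker S'$ has dimension $p$. Restricting a form to a subspace changes the dimension of its kernel by at most the codimension. By (2.1), the multiplicity of $\lambda$ therefore differs from $p$ by at most $C_0$.

It remains to check stability. The derivatives of $f(b)$ at $b_*$ lie in $\ker d\Phi(f)$, and $d\Psi(0)$ maps them onto its target by Step 5. The map $d\Phi(f)$ sends $h_1,\dots,h_J$ to a basis. All these functions lie in $C_c^\infty(O)$ and vanish on $U''$. ∎

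### 6.2 Proof of Main Theorem 1

By Lemma 3.2, choose a metric $g_0$ with a round tube $U_0$. For the density statement, take $g_0$ close to the given metric and $O=M$. For the last statement, take $U_0\subset O$ and $g_0=\tilde g$ outside $O$. With the empty constraint, these data form a stable triple.

Apply Theorem 3.4 repeatedly, with $k=j+1$ in the $j$-th step. This produces numbers $\lambda_j\in\mathcal S$, functions $f_j$ and maps $\Psi_j$. Choose $\lambda_j\geq j$ so large that the constant $C_0$ of that step is at most $\nu(\lambda_j)/j$. Let the domain of $\Psi_j$ contain the closed $C^2$-ball of radius $r_j$. Given $\varepsilon>0$, we require
$$\|f_j\|_{C^{j+1}}\leq2^{-j}\min(\varepsilon,r_1,\dots,r_{j-1}).$$
Then $f=\sum_jf_j$ is smooth, is constant outside $O$, and has $C^2$-norm at most $\varepsilon$.

Each step keeps all earlier constraints, so $\Psi_j(f_{j+1}+\dots+f_i)=0$ for all $i>j$. By continuity, $\Psi_j(\sum_{i>j}f_i)=0$. Hence $g=e^{2f}g_0$ satisfies
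$$|\mu^g(\lambda_j)-\nu(\lambda_j)|\leq\nu(\lambda_j)/j\qquad\text{for all }j.\qquad∎$$

## 7 The Laplace Operator

> **Abstract.** We go through the places where the form of the operator was used.

*Proof of Main Theorem 2.* Take $\Sigma=\mathbb K=\mathbb R$ and $P=\Delta-\lambda^2$. Normalize so that $\lambda^2=l(l+m-1)$. Let $\mathcal M_l$ be the spherical harmonics of degree $l$, and let $G=G^0$.

**Step 1** (tubes). Spin structures are dropped from Definition 3.1. In Lemma 3.2, run through the closed geodesic twice if its normal bundle is not orientable. Then require only that the new normal holonomy has order dividing the odd number $q$.

**Step 2** (the sphere). Lemma 2.2(1) and (2) hold with $H=s^my_l$ for odd $m$ and $H=j_l$ for even $m$. Part (3) was used only to span $\operatorname{End}_{\mathbb K}\Sigma$. This space is now $\mathbb R$, and it suffices that $H_\infty\not\equiv0$.

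In Lemma 4.3, the kernel of $y_0$ is a polynomial in $\langle x,y\rangle$, so $y_0$ is the form of a function of $\Delta$. Lemma 5.1 follows by taking one component of the spinorial solution on the sphere.

**Step 3** (regularity and locality). In Lemma 4.1, write the eigenvalues as $\alpha_i(\alpha_i+m-1)$ with $\alpha_i>0$. The same extension is then harmonic. In Lemma 4.2, use the even functions
$$\tilde\zeta(t)=\frac{\zeta(t-\lambda)+\zeta(t+\lambda)}{1+\zeta(2\lambda)},\qquad\tilde h(t)=\frac{1-\tilde\zeta(t)}{t^2-\lambda^2}$$
of $t=\sqrt\Delta$, together with finite propagation speed for $\cos(s\sqrt\Delta)$. The functions of $t$ that represent $\Pi$ and $G_M-\tilde h(\sqrt\Delta)$ are again $O(\tilde\zeta)$.

**Step 4** (from potentials to metrics). Put $\alpha=(m-2)/2$. Multiplication by $e^{\alpha f}$ identifies $\ker(\Delta^{e^{2f}g}-\lambda^2)$ with $\ker(P+w(f))$, where now
$$w(f)=-\mathcal Lf+\mathcal N(f),\qquad\mathcal L=\alpha\Delta+2\lambda^2,\qquad\mathcal N(f)=\lambda^2(1+2f-e^{2f})+\alpha^2|df|^2 .$$
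The map $w:C^2(M)\to C^0(M)$ is smooth and local. It remains to construct $f_0$ for the potential (6.1). Write this potential as $w_0=w_c+w_1$, with $w_c$ constant and $w_1$ supported in $\operatorname{supp}\chi$.

Since $\alpha>0$, the operator $\mathcal L^{-1}$ is uniformly bounded on each Sobolev space. At a fixed positive distance from the support of $F$, the function $\mathcal L^{-1}F$ and any fixed number of its derivatives are $O(e^{-c\lambda}\|F\|)$. This follows from the energy estimate with weight $e^{c\lambda\operatorname{dist}(\cdot,\operatorname{supp}F)}$ and interior regularity.

Choose $\chi_1,\chi_2\in C_c^\infty(U')$ with $\chi_1=1$ near $\operatorname{supp}\chi$ and $\chi_2=1$ near $\operatorname{supp}\chi_1$. Put
$$u_1=-\chi_1\mathcal L^{-1}w_1,\qquad u_2=\chi_2\mathcal L^{-1}\mathcal N(u_1),\qquad f_0=-\frac{w_c}{2\lambda^2}+u_1+u_2 .$$
Up to powers of $l$, the $C^k$-norm of $u_1$ is at most $\sigma^{0.98}$, and those of $u_2$ and $w_c$ are at most $\sigma^{1.96}$. The cutoff errors are negligible, so
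$$w(f_0)-w_0=\mathcal N(f_0)-\mathcal N(u_1)+\text{negligible}=O(\sigma^{2.9})$$
in $C^0$, and likewise for the derivative in $b$. This is absorbed by the error in (6.2). Moreover $\|f_0\|_{C^k}\leq\sigma^{0.95}$, and outside $U'$ the function $f_0$ is a constant independent of $b$.

By locality, $w(f(b))-w(f_0(b))$ is supported in $\Omega$. The rest of Section 6 applies unchanged. ∎
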